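# Linear-Time Algorithms for Chordal Vertex Deletion and Chordal Editing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a $2^{O(k)}(n+m)$ time algorithm for deleting at most $k$ vertices from a graph so that it becomes chordal, where $n$ and $m$ are the numbers of vertices and edges. This is the first algorithm for Chordal Vertex Deletion that takes linear time for each fixed $k$. It improves on the $2^{O(k\log k)}n^{O(1)}$ time algorithm of Cao and Marx, and under the Exponential Time Hypothesis the factor $2^{O(k)}$ cannot be replaced by $2^{o(k)}$.

We also give an $f(k)(n+m)$ time algorithm for Chordal Editing, which has separate budgets for vertex deletions, edge deletions, and edge additions. Chordal Edge Deletion is a special case. Both algorithms rest on a procedure that decomposes a hole in $O(k(n+m))$ time and needs neither a shortest hole nor an approximate solution.

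## 1 Introduction

A graph is *chordal* if it has no *hole*, that is, no induced cycle of length at least four. Rose, Tarjan, and Lueker [RTL76] showed in 1976 that chordal graphs can be recognized in linear time. In 2003, Cai [Cai03] asked whether it is fixed-parameter tractable to recognize the graphs that become chordal after $k$ vertices are deleted. Marx [Mar10] proved that it is. It has remained open whether these graphs can be recognized as fast as chordal graphs themselves, in linear time for each fixed $k$. We show that they can, even if edges may also be deleted and added.

**Deleting vertices.** A *solution* of a graph $G$ is a set $Y\subseteq V(G)$ such that $G-Y$ is chordal. Throughout, $n=|V(G)|$ and $m=|E(G)|$.

**Theorem 1.1.** *Given $G$ and $k$, one can deterministically find a solution of size at most $k$, or decide that there is none, in time $2^{O(k)}(n+m)$.*

Parameterized linear-time algorithms are known for several neighboring problems. These include adding $k$ edges to obtain a chordal graph [KST99, Cai96], and deleting $k$ vertices to obtain an interval graph [Cao16] or a unit interval graph [Cao17]. In those problems, long holes either rule out a solution or are easy to handle once the small obstructions are gone. For chordal deletion, long holes are the main difficulty.

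The best previous bound was $2^{O(k\log k)}n^{O(1)}$, due to Cao and Marx [CM16]. Their algorithm performs $n$ rounds of iterative compression and repeatedly computes a shortest hole. Both steps stand in the way of linear time. Indeed, no linear-time algorithm is known even for detecting a hole of length four.

Theorem 1.1 also has single-exponential dependence on $k$. The question of such a dependence was discussed in [CM16], and Guillemot [Gui26] recently made partial progress on it. Włodarczyk [Wło23] gave a single-exponential algorithm when the parameter is treewidth. Vertex Cover reduces to our problem with the same $k$, by adding a path of length three parallel to every edge. Hence the Exponential Time Hypothesis excludes time $2^{o(k)}n^{O(1)}$ [IPZ01].

**Editing.** In Chordal Editing we are given budgets $k_1,k_2,k_3$. The task is to make $G$ chordal by deleting at most $k_1$ vertices, deleting at most $k_2$ edges, and adding at most $k_3$ edges. The algorithm of [CM16] solves this problem too, with $k=k_1+k_2+k_3$.

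**Theorem 1.2.** *Chordal Editing can be solved deterministically in time $f(k)(n+m)$, where $k=k_1+k_2+k_3$ and $f$ is a computable function.*

To our knowledge this is new already for Chordal Edge Deletion, where $k_1=k_3=0$. One subroutine uses Courcelle's theorem, so our bound on $f$ is worse than the dependence on $k$ in [CM16].

**Approximation.** Polynomial-time algorithms that find a solution of size $k^{O(1)}$ were developed for kernelization [JP18, ALMSZ19] and for the Erdős–Pósa property of holes [KK20]. On the way to Theorem 1.1 we obtain one that is linear in the size of the graph.

**Theorem 1.3.** *Given $G$ and $k\ge1$, one can find a solution of size $O(k^3)$, or conclude that there is no solution of size at most $k$, in time $O(k^3(n+m))$.*

**Our techniques.** From Cao and Marx [CM16] we take the plan of dividing a hole into a few well-behaved segments and cutting a segment at a canonical separator. They obtain the segments from a shortest hole and a known small solution. We show that one breadth-first search gives a hole that is good enough. We then bound the number of segments by growing ears on it, an argument related to the cycle packings of Kim and Kwon [KK20].

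For Theorem 1.1 we use iterative compression [RSV04], but for only $O(k^3)$ rounds. Each branch either deletes a vertex or merges two undeletable vertices. A similar measure is used for Feedback Vertex Set in [CFLLV08], and the matroid of [Wło23] similarly bounds the number of connections across a small boundary. We also use contractions that preserve chordality in both directions, as in [JKW21].

**Organization of the paper.** Section 2 explains the ideas, and Section 3 collects notation and basic facts. Section 4 states four main lemmas and derives the theorems from them. Sections 5–8 prove one main lemma each.

## 2 Overview

**Strips.** Suppose a connected set $B$ is attached to the rest of the graph through two cliques, and its closed neighborhood is chordal. A hole that goes deep into $B$ must enter through one clique and leave through the other. Deletions deep in $B$ are therefore useful only if they separate the two sides. By chordality, disjoint paths through $B$ can all be attached to the same vertex on each side. So a solution either deletes one of four specific vertices, or its deletions deep in $B$ can be dropped or replaced by one fixed minimum cut.

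**Decomposing a hole.** Take a vertex $b$ on any hole, and join its two neighbors on the hole by a shortest path avoiding the other neighbors of $b$. Only neighbors of $b$ can give shortcuts for this path. We pass to a subpath $R$ on which the set of adjacent neighbors of $b$ is constant, chosen so that five more vertices close it into a hole.

Two things can prevent the surroundings of $R$ from being a strip: paths that leave $R$ and return elsewhere, and holes close to a single point of $R$. If these occur at many places, we find $O(k)$ vertices that every solution must meet. Otherwise all but $O(k)$ vertices of the hole lie in $O(k)$ strips. This gives Theorem 1.3. With cuts that contain both vertices and edges, it gives Theorem 1.2.

**Compression.** Let $X$ be an undeletable set such that $G-X$ is chordal. Going up the elimination forest of $G-X$, we find the first subtree that is not a strip. Its children are strips, and paths through at most two of them either close a hole or connect two non-adjacent vertices of $X$. There are only $O(1)$ sensible ways to break these paths. If a connection is not broken, we can merge its two ends. Every branch thus decreases $k+|X|$.

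## 3 Preliminaries

**Graphs.** Graphs are simple, and $\|G\|=|V(G)|+|E(G)|$. For a vertex set $B$, the set $N(B)$ consists of the vertices outside $B$ with a neighbor in $B$, and $N[B]=B\cup N(B)$. We call a vertex set *connected* or *chordal* if the subgraph it induces is. Connected sets are non-empty. Two disjoint sets are *adjacent* if an edge joins them, and *anticomplete* otherwise. An *arc* of a hole is a subpath of it, and its *outer neighbors* are the vertices just before and just after it on the hole.

**Edits.** An *operation* deletes a vertex, deletes an edge, or adds an edge. It *touches* the one or two vertices involved, and it is *inside* $S$ if it touches only vertices of $S$. An *edit* is a set of operations that makes $G$ chordal, where edge operations do not touch deleted vertices. For every hole, every edit has an operation inside that hole. A solution can be viewed as an edit.

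**Chordal graphs.** We use the following known facts.

- Chordal graphs are the intersection graphs of subtrees of a tree [Gav74]. In particular, they are closed under contracting edges.
- In linear time one can find either a hole or a *perfect elimination order*, in which the later neighbors of each vertex form a clique [RTL76, TY84].
- Given a list of cliques of a graph that includes all maximal cliques, chordality can be tested in time linear in the total size of the list. This is because such a list is an acyclic hypergraph exactly when the graph is chordal [BFMY83], and acyclicity can be tested in linear time [TY84].

**Lemma 3.1.**

(a) *If two non-adjacent neighbors $p,q$ of $s$ are joined by a walk whose interior avoids $N[s]$, then $s$ and the walk contain a hole through $p,s,q$.*

(b) *Let $A_1,A_2,A_3,A_4$ be disjoint connected sets. If cyclically consecutive sets are adjacent and opposite sets are anticomplete, then their union contains a hole.*

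(c) *In a chordal graph, a vertex outside an induced path that is adjacent to both ends is adjacent to the whole path.*

(d) *In a chordal graph, if both ends of an edge lie in $N(A)$ for a connected set $A$, then they have a common neighbor in $A$.*

*Proof.* For (a), take a shortest $p$–$q$ path on the vertices of the walk. For (b), contracting the four sets gives a hole. If (c) fails, two successive neighbors of the vertex along the path close a hole with it. If (d) fails, a shortest path in $A$ between the neighborhoods of the two ends closes a hole with the edge. ∎

**Lemma 3.2.** *Let $C$ be a hole that meets $B$ and is not contained in $N[B]$. Every maximal arc of $C$ in $B$, and every maximal arc outside $N[B]$, has as outer neighbors two distinct non-adjacent vertices of $N(B)$.*

*Proof.* The outer neighbors lie in $N(B)$ by maximality. On $C$ they separate a vertex of $B$ from a vertex outside $N[B]$, so they are distinct and not consecutive. ∎

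## 4 Roadmap

### 4.1 Strips

A *strip* is a triple $(B,Z,K)$ such that $B$ is connected, $N[B]$ is chordal, and $N(B)$ is the disjoint union of the cliques $Z$ and $K$. Let $u\in K$ be such that $L=Z\setminus N(u)$ is non-empty. The *core* of the strip with respect to $u$ is
$$B^\circ=B\setminus(N(L)\cup N(u)).$$

**Main Lemma 1.** *Given a strip, such a vertex $u$, and $k\ge1$, one can compute in time $O(k\|G\|)$ a set $S$ of at most four vertices and a set $D\subseteq B^\circ$ of at most $k$ vertices with the following property. For every solution $Y$ with $|Y|\le k$ and $Y\cap S=\emptyset$, either*

1. *$Y\setminus B^\circ$ is a solution, or*
2. *$D\neq\emptyset$, and $(Y\setminus B^\circ)\cup D$ is a solution of size at most $|Y|$.*

### 4.2 Decomposing a hole

Let $q_1\dots q_h$ be an induced path. For $1\le i$ and $i+4\le j\le h$, let $B_{ij}$ be the component of $G-N[q_i]-N[q_j]$ containing $q_{i+2},\dots,q_{j-2}$. The path is *clean* if there is a possibly empty clique $A$, disjoint from the path, such that:

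- **(C1)** Every vertex of $A$ is adjacent to the whole path. The neighbors on the path of any other vertex lie among three consecutive vertices.
- **(C2)** Every set $N[B_{ij}]\cup\{q_i,q_j\}$ is chordal.
- **(C3)** Every path from $N(q_i)\setminus A$ to $N(q_j)\setminus A$ with interior in $B_{ij}$ has at least $(j-i-3)/3$ edges.

By (C2) and Lemma 3.1(a), the sets $N(B_{ij})\cap N(q_i)$ and $N(B_{ij})\cap N(q_j)$ are cliques. Their union is $N(B_{ij})$.

**Main Lemma 2.** *Given a non-chordal graph $G$ and $k\ge1$, one can compute in time $O(k\|G\|)$ either*

1. *a set $S$ of $O(k)$ vertices such that every edit of size at most $k$ has an operation inside $S$, or*
2. *a hole $C$ and $O(k)$ disjoint clean subpaths of $C$, with their cliques $A$, that cover all but $O(k)$ vertices of $C$.*

### 4.3 Compression and editing

**Main Lemma 3.** *Given $G$, a solution $X$, and $k$, one can find a solution of size at most $k$ disjoint from $X$, or decide that there is none, in time $2^{O(k+|X|)}\|G\|$.*

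Call an edit *feasible* if it respects the budgets $k_1,k_2,k_3$.

**Main Lemma 4.** *Given $G$, budgets with sum $k\ge1$, and a clean path $q_1\dots q_h$, one can list $O(k^4)$ operations in time $f(k)\|G\|$ with the following property. If a feasible edit of minimum size touches some $q_s$ with $30k<s\le h-30k$, then some feasible edit contains a listed operation.*

### 4.4 Proofs of the theorems

*Proof of Theorem 1.3.* For a non-chordal graph $G$, we compute a set $T$ of $O(k^2)$ vertices such that, if $G$ has a solution of size at most $k$, then some minimum solution meets $T$.

Apply Main Lemma 2. In the first outcome take $T=S$. In the second, consider each clean path $q_1\dots q_h$ with $h\ge7$. Put
$$B=B_{1h},\qquad Z=N(B)\cap N(q_1),\qquad K=N(B)\setminus Z,\qquad u=q_{h-1}.$$
This is a strip, and $q_2\in L\subseteq N(q_1)\setminus A$. By (C1), its core contains $q_4,\dots,q_{h-3}$. Let $T$ consist of the sets $S$ and $D$ that Main Lemma 1 gives for these strips, together with the $O(k)$ vertices of $C$ that lie in no core.

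Suppose a minimum solution $Y$ has size at most $k$ and avoids $T$. It meets $C$, so it meets a core $B^\circ$. Then $Y\setminus B^\circ$ is too small to be a solution. Main Lemma 1 therefore gives a minimum solution containing the non-empty set $D\subseteq T$.

Computing $T$ takes $O(k^2\|G\|)$ time. We delete $T$ and repeat while the graph is not chordal, for at most $k$ rounds. If the optimum is at most $k$, it decreases in each round, so the final graph is chordal. ∎

*Proof of Theorem 1.1.* Use Theorem 1.3 to reject or to obtain a solution $\{x_1,\dots,x_r\}$ with $r=O(k^3)$. Let $G_i=G-\{x_{i+1},\dots,x_r\}$. Then $Y_0=\emptyset$ is a solution of $G_0$.

Given a solution $Y_{i-1}$ of $G_{i-1}$ of size at most $k$, the set $W=Y_{i-1}\cup\{x_i\}$ is a solution of $G_i$. For every $W'\subseteq W$ with $|W'|\le k$, apply Main Lemma 3 to $G_i-W'$, with $X=W\setminus W'$ and budget $k-|W'|$. If a call succeeds, its output together with $W'$ is $Y_i$. If none does, then $G_i$, and hence $G$, has no solution of size at most $k$. In total there are $O(k^32^k)$ calls. ∎

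*Proof of Theorem 1.2.* Accept if $G$ is chordal, and otherwise reject if $k=0$. In the remaining case we list $k^{O(1)}$ operations such that, if a feasible edit exists, some feasible edit contains one of them. We then branch on performing a listed operation and decreasing the corresponding budget. The recursion has depth at most $k$.

Apply Main Lemma 2. In the first outcome, list all operations inside $S$. In the second, let $S$ consist of the uncovered vertices of $C$ and the first and last $30k$ vertices of each clean path. List all operations inside $S$, and those given by Main Lemma 4 for each clean path.

Consider a feasible edit of minimum size. If $V(C)\subseteq S$, it has an operation inside $S$. Otherwise $|C|>60k$. Triangulating $C$ takes $|C|-3$ chords, so the edit deletes a vertex or an edge of $C$. Either this operation is inside $S$, or Main Lemma 4 applies. ∎

## 5 Cutting a strip

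This section proves Main Lemma 1. Put $L'=K\setminus N(L)$. Then $L$ and $L'$ are anticomplete cliques, and $u\in L'$. A *crossing* is a path from $L$ to $L'$ with interior in $B$.

**Lemma 5.1.** *If $Y$ is a solution and $G-Y$ contains a crossing, then $Y\setminus B^\circ$ is a solution.*

*Proof.* Suppose a hole $C$ avoids $Y\setminus B^\circ$. It contains a vertex $w\in B^\circ$, and it is not contained in the chordal set $N[B]$. Take the maximal arc of $C$ in $N[B]$ that contains $w$. It is an induced path whose ends are non-adjacent vertices of $N(B)$, say $p\in Z$ and $q\in K$.

No vertex of $L\cup\{u\}$ is adjacent to both $p$ and $q$. If such a vertex were off the arc, it would be adjacent to $w$ by Lemma 3.1(c). If it were on the arc, it would be the only interior vertex, whereas $w$ is an interior vertex. Applying this to $u$ gives $p\in L$, and applying it to the vertices of $L$ gives $q\in L'$.

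Let $O$ be the rest of $C$. A vertex of $O\cap N(B)$ would be adjacent to $p$ or $q$, so it would extend the arc. Hence $O$ avoids $N(B)$, and so it avoids $N[B]$. Now apply Lemma 3.1(b) to $L\setminus Y$, the interior of the crossing, $L'\setminus Y$, and $O$. It gives a hole in $G-Y$, a contradiction. ∎

Define
$$Q=(N[B]\cap N(L))\setminus N[u],\qquad Q'=(N[B]\cap N(u))\setminus N(L).$$
Then $Q\subseteq B$ and $Q'\subseteq B\cup L'$. A *link* is a path in $B^\circ$, possibly a single vertex, from a neighbor of $Q$ to a neighbor of $Q'$.

**Lemma 5.2.** *Every hole that meets $B^\circ$ contains a link.*

*Proof.* Take a maximal arc of the hole in $B^\circ$. By Lemma 3.2, its outer neighbors are non-adjacent. Each of them lies in $N(L)\cup N(u)$. If both lay in $N(L)$, or both in $N(u)$, Lemma 3.1(b) would give a hole in $N[B]$. So one is in $Q$ and the other is in $Q'$. ∎

**Lemma 5.3.** *If $Q$ and $Q'$ are anticomplete, then the neighborhoods in $Q$ of any two links are comparable by inclusion, and so are their neighborhoods in $Q'$.*

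*Proof.* Let $P_1,P_2$ be links, and suppose $a_1,a_2\in Q$ are such that $a_i$ is adjacent to $P_i$ but not to the other link. The set $F=P_1\cup P_2\cup Q'\cup\{u\}$ is connected and anticomplete to $L$. Both $a_1$ and $a_2$ are adjacent to $F$ and to $L$, so $a_1a_2$ is an edge by Lemma 3.1(b). By Lemma 3.1(d), they have a common neighbor in $F$. This is impossible, as $Q$ is anticomplete to $Q'\cup\{u\}$.

For $Q'$, use $F=P_1\cup P_2\cup Q\cup L$, and $\{u\}$ in place of $L$. ∎

*Proof of Main Lemma 1.* For $a\in Q$ and $b\in Q'$, let $S(a,b)=\{x,a,b,u\}$, where $x$ is a neighbor of $a$ in $L$. If there is an edge $ab$ between $Q$ and $Q'$, then $S(a,b)$ contains a crossing. We return it with $D=\emptyset$, and Lemma 5.1 applies.

Otherwise, use augmenting paths to find as many disjoint links $P_1,\dots,P_d$ as possible, stopping at $d=k+1$. If $d=0$, no hole meets $B^\circ$ by Lemma 5.2, and we return $S=D=\emptyset$. If $d\ge1$, Lemma 5.3 gives $a\in Q$ and $b\in Q'$ adjacent to every $P_i$. Return $S=S(a,b)$. If $d\le k$, let $D$ be a set of $d$ vertices of $B^\circ$ that meets all links, given by Menger's theorem. If $d=k+1$, let $D=\emptyset$.

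Let $Y$ be as in the statement. If it misses some $P_i$, then $S\cup P_i$ contains a crossing, and Lemma 5.1 applies. Otherwise $d\le|Y\cap B^\circ|\le k$. Then $D$ meets all holes that meet $B^\circ$, and $Y\setminus B^\circ$ meets all other holes. ∎

## 6 Decomposing a hole in linear time

This section proves Main Lemma 2. Whenever we find a hole of constant length, we return its vertex set as the first outcome.

### 6.1 A path without shortcuts

**Lemma 6.1.** *In linear time one can find either a hole of length at most seven, or a hole $C$, a subpath $R=r_1\dots r_\ell$ containing all but at most five vertices of $C$, and a clique $A$, such that*

- *$R$ is induced, and every vertex of $A$ is adjacent to all of $R$;*
- *every vertex of $N(R)\setminus A$ has at most three neighbors on $R$, and they are consecutive.*

*Proof.* Find a hole, and let $a,b,c$ be consecutive on it. Let $a\,p_1\dots p_h\,c$ be a shortest $a$–$c$ path with interior outside $N[b]$. If $h=1$, we have a hole of length four, so assume $h\ge2$.

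Put $\tau_s=N(p_s)\cap N(b)$. Call $s<h$ a *loss* if $\tau_s\not\subseteq\tau_{s+1}$, and a *gain* if $\tau_{s+1}\not\subseteq\tau_s$. The vertex $a$ makes $1$ a loss, and $c$ makes $h-1$ a gain. Let $j$ be the first gain, and let $i$ be the last loss with $i\le j$. Choose $w\in\tau_i\setminus\tau_{i+1}$ and $w'\in\tau_{j+1}\setminus\tau_j$.

If $i=j$, apply Lemma 3.1(a) at $p_i$ with the walk $w,b,w',p_{i+1}$. It gives a hole of length at most five.

If $i<j$, then $\tau_{i+1}=\dots=\tau_j$. Call this set $A$, and let $R=p_{i+1}\dots p_j$. None of $b,w,w'$ has a neighbor on $R$. So Lemma 3.1(a) at $p_{i+1}$ gives a hole $C$ inside $\{b,w,w',p_i,\dots,p_{j+1}\}$. Each vertex of $R$ has only two neighbors in this set, so $C$ contains $R$.

The vertices of $N[b]\setminus A$ have no neighbor on $R$. As the path was shortest, a vertex outside $N[b]$ has its neighbors on $R$ among three consecutive vertices.

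If $\ell\le2$, then $|C|\le7$. If $\ell\ge3$ and $A$ is not a clique, there is a hole of length four. The same is true if a vertex outside $R$ is adjacent to $r_{s-1}$ and $r_{s+1}$ but not to $r_s$. In all other cases $C,R,A$ are as required. ∎

Fix $C,R,A$, and put $U=N(R)\setminus A$. For $v\in U$, let $\mathrm{first}(v)$ and $\mathrm{last}(v)$ be the smallest and largest index of a neighbor of $v$ on $R$.

### 6.2 Jumps

A *jump* is a path with ends $v,v'\in U$ and with possibly empty interior outside $N[R]$, such that $\mathrm{last}(v)+2\le\mathrm{first}(v')$. Its *feet* are the indices $\mathrm{last}(v)$ and $\mathrm{first}(v')$.

**Lemma 6.2.** *In time $O(k\|G\|)$ one can either obtain the first outcome of Main Lemma 2, or mark $O(k)$ indices, including $1$ and $\ell$, so that every foot of every jump is within distance three of a marked index.*

*Proof.* We grow a subgraph $F$ of $G-A$, starting with $F=R$ and with $1$ and $\ell$ marked. For every $v\in U\cap V(F)$, we keep the indices of all neighbors of $v$ on $R$ marked.

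Suppose a jump with ends $v,v'$ has a foot $t$ at distance at least four from all marks. By symmetry assume $t=\mathrm{last}(v)$. Then $v\notin V(F)$. Start at $r_t$, go to $v$, follow the jump to $v'$, and go to $r_{\mathrm{first}(v')}$, stopping at the first return to $F$. Add this path to $F$ as an *ear*, and update the marks. This adds at most six marks.

Such a jump can be found in linear time. Edges inside $U$ are checked directly. For each component of $G-N[R]$, compute the largest value of $\mathrm{first}$ and the smallest value of $\mathrm{last}$ over its neighbors in $U$, and compare each of these neighbors with the two values.

If the process stops with at most $4k$ ears, the marks are as required. Otherwise we stop at $4k+1$ ears and return the set $S$ of their ends.

*Claim.* Every cycle of $F$ contains a subpath $r_{s-1}r_sr_{s+1}$ such that $r_s$ is adjacent in $G$ to no other vertex of the cycle.

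To prove the claim, take the last ear that shares an edge with the cycle, with $t,v,v'$ as above. Let $F'$ be the graph just after this ear was added. The cycle lies in $F'$ and contains the whole ear. The indices $t-3,\dots,t+3$ were unmarked before, so from $r_t$ the cycle follows $R$ at least to $r_{t+2}$ or to $r_{t-4}$. The neighbors of $v$ have indices in $[t-2,t]$, and those of $v'$ have indices at least $t+2$. Hence neither $r_{t+1}$ nor $r_{t-3}$ has a neighbor in $V(F')\setminus V(R)$. This proves the claim.

Suppose an edit of size at most $k$ deletes no vertex of $S$. Remove from $F$ the vertices and edges that it deletes. Also remove all edges of $R$ incident to an end of an added edge. The cycle space of $F$ has dimension $4k+1$, and vertices outside $S$ have degree at most two in $F$. Each operation thus lowers the dimension by at most four, so a cycle survives.

For this cycle, no added edge touches $r_{s-1}$, $r_s$, or $r_{s+1}$. Lemma 3.1(a) at $r_s$ gives a hole in the edited graph, a contradiction. ∎

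### 6.3 Local holes

Assume that Lemma 6.2 returned marks. Call an index *free* if its distance from every mark is at least six. If $t$ is free, then none of $t,t+1,t+2$ is a foot. This remains true when more marks are added.

We assign *positions* as follows. Put $\pi(r_s)=s$, and $\pi(v)=\mathrm{first}(v)$ for $v\in U$. For each component of $G-N[R]$ with a neighbor in $U$, choose one such neighbor and give its position to all vertices of the component. Other vertices have no position.

For a set $I$ of indices, let $V_I$ be the set of vertices with position in $I$. Each $V_{\{s\}}$ is connected and contains $r_s$. The vertices of $N(r_t)\setminus A$ have positions in $[t-2,t+1]$.

**Lemma 6.3.**

(a) *If $y$ has a free position, then every neighbor of $y$ outside $A$ has a position, and it differs from $\pi(y)$ by at most three.*

(b) *Let $y,y'\in N[R]\setminus N[r_t]$ with $\pi(y)<t<\pi(y')$, where at least one of these two positions is free. Then no $y$–$y'$ path has its interior outside $N[R]$.*

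*Proof.* (a) Let $v\in U$ have a free position, and let $v'\in U$ be adjacent to $v$, or to a component of $G-N[R]$ that is adjacent to $v$. Since $v$ is not an end of a jump, we have $\mathrm{first}(v')\le\mathrm{last}(v)+1$ and $\mathrm{last}(v')\ge\mathrm{first}(v)-1$. So $|\pi(v)-\pi(v')|\le3$. This covers all edges with no end on $R$. For the other edges the statement is immediate.

(b) If both ends are in $U$, the path is a jump with an end at a free position, which is impossible. Otherwise the path is a single edge with an end on $R$. This is impossible because $R$ is induced and neighborhoods on $R$ of vertices of $U$ are consecutive. ∎

The next lemma reduces chordality along a free interval to tests on short windows.

**Lemma 6.4.** *Let $I$ be an interval of free indices. If $A\cup V_J$ is chordal for every interval $J\subseteq I$ with $|J|\le7$, then $A\cup V_I$ is chordal.*

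*Proof.* We work in $G'=G[A\cup V_I]$. Suppose it has a hole. Let $y$ be a vertex of smallest position on the hole, and put $t=\pi(y)+3$. By assumption, the hole also has a vertex of position at least $t+2$.

Let $\Gamma$ be the component of $G'-N[r_t]$ containing $r_{t+2}$. It contains all vertices of $G'$ of position at least $t+2$. By Lemma 6.3(b), its vertices in $N[R]$ have positions greater than $t$. By Lemma 6.3(a), all its vertices then have positions at least $t-2$. Since $N(\Gamma)\subseteq N(r_t)$, we get $y\notin N[\Gamma]$. So Lemma 3.2 gives two non-adjacent vertices $p,q\in N(\Gamma)$.

Each of $p,q$ can reach $r_{t+2}$ through vertices of $\Gamma$ of position at most $t+4$. For a vertex of $A$, one edge suffices. Otherwise, follow a path into $\Gamma$ toward $r_{t+2}$ until it first reaches a position $s\ge t+2$. By Lemma 6.3(a), $s\le t+4$. Continue inside $V_{\{s\}}$ to $r_s$, and then along $R$.

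Lemma 3.1(a) at $r_t$ now gives a hole in $A\cup V_J$ for $J=I\cap[t-2,t+4]$, a contradiction. ∎

*Proof of Main Lemma 2.* A *window* is a set $J=I\cap[t,t+6]$, where $I$ is a maximal interval of free indices and $t\in I$.

All sets $A\cup V_J$ can be tested for holes in linear total time. Group the windows by $t$ modulo ten. By Lemma 6.3(a), the sets $V_J$ in one group are pairwise anticomplete. Since $A$ is a clique, a hole in their union with $A$ lies in a single set $A\cup V_J$. Thus ten chordality tests suffice.

As long as some $A\cup V_J$ contains a hole, record that hole, mark all indices of $J$, and recompute the windows. The recorded holes are disjoint outside $A$, and each has at most two vertices in $A$.

If we record $k+1$ holes, we stop and return the set $S$ of their vertices in $A$. An edit of size at most $k$ has an operation inside each of these holes, so one operation is inside two of them. That operation is inside $S$.

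Otherwise we finish with $O(k)$ marks. By Lemma 6.4, $A\cup V_I$ is chordal for every maximal free interval $I=[\alpha,\beta]$. Return $C$ and the non-empty paths $r_{\alpha+2}\dots r_{\beta-2}$. There are $O(k)$ of them, and they cover all but $O(k)$ vertices of $C$.

It remains to check that they are clean. Condition (C1) follows from Lemma 6.1. Let $r_i,r_j$ lie on one of these paths, with $j\ge i+4$, and let $B$ be the corresponding component of $G-N[r_i]-N[r_j]$. By Lemma 6.3(b), applied with $t=i$ and with $t=j$, the vertices of $B\cap N[R]$ have positions strictly between $i$ and $j$. Together with Lemma 6.3(a) and $N(B)\subseteq N(r_i)\cup N(r_j)$, this gives
$$N[B]\cup\{r_i,r_j\}\subseteq A\cup V_{[i-2,j+2]}\subseteq A\cup V_I,$$
which proves (C2).

A path as in (C3) goes from position at most $i+1$ to position at least $j-2$. All its positions are free, so each edge changes the position by at most three. This proves (C3). ∎

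## 7 Compression in linear time

This section proves Main Lemma 3. Write $H=G-X$.

### 7.1 Merging two undeletable vertices

Let $P\subseteq V(H)$ be connected with $N[P]$ chordal, and let $x,x'\in X\cap N(P)$ be distinct and non-adjacent. A *bypass* is a path with interior outside $N[P]$ of one of two forms:

- a path of length two between non-adjacent vertices of $N(P)$, at least one of which is $x$ or $x'$;
- a path of length three between $x$ and $x'$.

A bypass can be found in linear time if one exists. By Lemma 3.1(b), its union with $P$ contains a hole.

Put $W=N[P]\cup N(x)\cup N(x')$. Let $G^*$ be obtained from $G$ by replacing $x,x'$ with one vertex $x^*$ whose neighborhood is $W\setminus\{x,x'\}$.

**Lemma 7.1.** *Every solution of $G$ disjoint from $P\cup\{x,x'\}$ is a solution of $G^*$. If there is no bypass, then every solution of $G^*$ avoiding $x^*$ is a solution of $G$.*

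*Proof.* For the first statement, let $Y$ be such a solution and represent $G-Y$ by subtrees of a tree. The union of the subtrees of $P\cup\{x,x'\}$ is a subtree, and it represents $x^*$.

For the second, we first show that no hole in $G[W]$ contains $x$ or $x'$. Let $O=N(x)\setminus N[P]$ and $O'=N(x')\setminus N[P]$. As there is no bypass, $O$ and $O'$ are disjoint, and every neighbor in $W$ of a vertex of $O$ lies in $N[x]$. The same holds for $O'$ and $x'$. So a hole in $G[W]$ through $x$ avoids $O$, and a hole through $x'$ avoids $O'$.

Suppose a hole in $G[W]$ contains $x$. Since $N[P]$ is chordal, the hole meets $O'$, and therefore avoids $x'$. The two neighbors of $x$ on it lie in $N[P]$. Replacing each maximal arc in $O'$ by $x'$ gives a walk in $N[P]$ between these two neighbors whose interior avoids $N[x]$. By Lemma 3.1(a), this contradicts the chordality of $N[P]$. The case of $x'$ is symmetric.

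Now let $Y$ be a solution of $G^*$ avoiding $x^*$, and suppose $G-Y$ has a hole. The hole must contain $x$ or $x'$, so it has a vertex $s\notin W$. The two neighbors of $s$ on the hole differ from $x$ and $x'$, and $s$ is not adjacent to $x^*$. Replace $x$ and $x'$ by $x^*$, and apply Lemma 3.1(a) at $s$. This gives a hole in $G^*-Y$, a contradiction. ∎

### 7.2 The first subtree that is not a strip

Fix a perfect elimination order of $H$. For $v\in V(H)$, let $B_v$ be the component containing $v$ of the subgraph induced by $v$ and the earlier vertices. Let $K_v$ be the clique of later neighbors of $v$ in $H$. Put $K_v^+=K_v\cup\{v\}$ and $Z_v=N(B_v)\cap X$.

The earliest vertex of an induced path in $H$ is one of its ends. It follows that $N(B_v)=Z_v\cup K_v$. The components of $B_v\setminus\{v\}$ are the sets $B_c$, where $c$ ranges over the *children* of $v$, that is, the vertices whose earliest later neighbor is $v$. For a child $c$ we have $v\in K_c\subseteq K_v^+$.

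Call $v$ *good* if $(B_v,Z_v,K_v)$ is a strip, and *bad* otherwise. Thus $v$ is good exactly when $Z_v$ is a clique and $N[B_v]$ is chordal.

**Lemma 7.2.** *The first bad vertex, if there is one, can be found in time $(|X|+2)^{O(1)}\|G\|$.*

*Proof.* Process the vertices in order. Compute $Z_v$ from $N(v)\cap X$ and the sets $Z_c$ of the children, and check that it is a clique. It remains to test $N[B_v]$, knowing that all children are good.

Contracting $B_c$ to a vertex $b_c$ preserves chordality. It also preserves the existence of a hole. A hole avoiding $B_c$ is unaffected. A hole meeting $B_c$ has an arc outside the chordal set $N[B_c]$, and by Lemmas 3.2 and 3.1(a) this arc yields a hole through $b_c$. So we may test the graph consisting of the cliques $Z_v$ and $K_v^+$ and the pairwise non-adjacent vertices $b_c$, where $N(b_c)=Z_c\cup K_c$.

If the sets $N(y)\cap Z_v$ for $y\in K_v^+$ do not form a chain, there is a hole of length four. Otherwise every maximal clique of $G[Z_v\cup K_v^+]$ has the form
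$$T\cup\{y\in K_v^+:T\subseteq N(y)\},$$
where $T$ is $Z_v$ or a member of the chain. There are at most $|X|+1$ such cliques. Every maximal clique containing $b_c$ is obtained by intersecting one of them with $Z_c\cup K_c$ and adding $b_c$.

We list all these cliques and apply the third fact of Section 3. This takes time $(|X|+2)^{O(1)}\big(|K_v^+|+\sum_c|K_c|\big)$. The bound follows because $\sum_v|K_v|=|E(H)|$. ∎

Let $c$ be good, and let $u\in K_c$ be such that $L=Z_c\setminus N(u)$ is non-empty. An *arm* for $(c,u)$ is the interior of a shortest path from $L$ to $u$ with interior in $B_c$. All vertices of an arm, except its first and last, lie in the core of $(B_c,Z_c,K_c)$ with respect to $u$.

**Lemma 7.3.** *Given the first bad vertex $v$, one can find in linear time a set $P\subseteq V(H)$, consisting of at most two arms and at most two other vertices, such that either*

1. *$X\cup P$ contains a hole, or*
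2. *$P$ is connected, $N[P]$ is chordal, and $X\cap N(P)$ contains two non-adjacent vertices, which are also returned.*

*Proof.* **Case 1: $N[B_v]$ contains a hole $C$.** Suppose $C$ meets $B_c$ for a child $c$. By Lemma 3.2, a maximal arc in $B_c$ has an outer neighbor in $K_c$, so an edge of $C$ joins $B_c$ to $K_v^+$. At most two edges of $C$ leave the clique $K_v^+$. Thus $C$ meets $B_c$ for at most two children.

For such a child, take a maximal arc $O$ of $C$ outside $N[B_c]$. Its outer neighbors are non-adjacent, say $z\in Z_c$ and $u\in K_c$. Then $z\in L=Z_c\setminus N(u)$. Apply Lemma 3.1(b) to $L$, an arm for $(c,u)$, $\{u\}$, and $O$. This gives a hole contained in the union of $X$, the arm, and $V(C)\setminus B_c$.

If the new hole meets the set of the second child, repeat the step for that child. Let $P$ consist of the arms used and $V(C)\cap K_v^+$.

**Case 2: $N[B_v]$ is chordal.** Then $Z_v$ contains non-adjacent vertices $x,x'$. Start with $P=\{v\}$.

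If $x$ is not adjacent to $v$, then $x\in Z_c\setminus N(v)$ for some child $c$. Add an arm for $(c,v)$ to $P$, and let $z\in Z_c\setminus N(v)$ be adjacent to the arm. Since $Z_c$ is a clique, $x'\notin Z_c$. So there is an $x'$–$v$ path whose interior is empty or lies in the set of another child. Let $O$ be this path without $v$. If $z$ were adjacent to $x'$, then $\{z\}$, the arm, $\{v\}$, and $O$ would give a hole in $N[B_v]$. Hence $z$ and $x'$ are distinct and non-adjacent, and we replace $x$ by $z$.

Treat $x'$ in the same way. Now $P\subseteq B_v$ is connected and adjacent to both $x$ and $x'$, and $N[P]\subseteq N[B_v]$ is chordal. ∎

### 7.3 Branching

*Proof of Main Lemma 3.* If $G$ is chordal, return the empty set. Otherwise, if $k=0$, reject. If all vertices of $H$ are good, every component of $H$ has a clique neighborhood and a chordal closed neighborhood. By Lemma 3.2, all holes then lie in $X$, and we reject.

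In the remaining case, compute $P$ by Lemmas 7.2 and 7.3, and apply Main Lemma 1 to the strip of each arm. The *candidates* are the following vertices, excluding those in $X$:

- the at most six vertices of $P$ outside the cores;
- the vertices of the sets $S$, and one vertex of each non-empty set $D$;
- in the second outcome of Lemma 7.3, the vertices of one bypass, if there is one.

There are at most $18$ candidates. For each one, we recurse with that vertex deleted and with budget $k-1$. In the second outcome, if there is no bypass, we also recurse on $G^*$, with budget $k$ and with $x,x'$ replaced by $x^*$ in $X$. By Lemma 7.1, every successful branch yields a valid answer.

Conversely, let $Y$ be a smallest solution disjoint from $X$, and suppose $|Y|\le k$. If $Y$ contains a candidate, the corresponding branch succeeds. Assume it contains none.

If $Y$ meets a core $B^\circ$, then $Y\setminus B^\circ$ is not a solution. Main Lemma 1 then gives a solution of the same size that is disjoint from $X$ and contains a candidate from $D$. If $Y$ meets no core, it avoids $X\cup P$. This excludes the first outcome of Lemma 7.3. It also excludes a bypass, since $Y$ would miss the hole formed by the bypass and $P$. So the branch on $G^*$ is taken, and it succeeds by Lemma 7.1.

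Each of the at most $19$ branches decreases $k+|X|$. No edges are ever added inside $H$, so all graphs in the recursion have size $O((|X|+1)\|G\|)$, measured in the original instance. Each node therefore takes time $(k+|X|+2)^{O(1)}\|G\|$. ∎

## 8 Editing along a clean path

This section proves Main Lemma 4. We may assume $h>60k$. For $i\le6k+1$ and $j\ge h-6k$, write $B=B_{ij}$, and put
$$Q=(N(B)\cap N(q_i))\setminus A,\qquad Q'=(N(B)\cap N(q_j))\setminus A.$$
Then $N(B)=Q\cup A\cup Q'$, and both $Q\cup A$ and $Q'\cup A$ are cliques. Since $j-i\ge48k$, condition (C3) shows that every $Q$–$Q'$ path with interior in $B$ has at least $14k$ interior vertices. In particular, $Q$ and $Q'$ are anticomplete.

A *cut* for $(i,j)$ is a set of vertices and edges of $G[B]$ that meets every such path. A cut is non-empty, because $q_{i+1}\dots q_{j-1}$ is such a path.

**Lemma 8.1.** *For $a+b\le k$, one can find an inclusion-minimal cut with at most $a$ vertices and at most $b$ edges, or decide that there is none, in time $f(k)\|G\|$.*

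*Proof.* Subdivide each edge of $G[B]$. Add a vertex $s$ adjacent to $N(Q)\cap B$ and a vertex $t$ adjacent to $N(Q')\cap B$. Cuts correspond to vertex sets separating $s$ from $t$.

The treewidth reduction theorem of Marx, O'Sullivan, and Razgon [MOR13] computes, in time $f(k)\|G\|$, a graph whose treewidth is bounded in terms of $k$ and which has exactly the same minimal $s$–$t$ separators of size at most $k$. Label the original vertices and the subdivision vertices in it. Being a minimal separator with at most $a$ vertices of the first kind and at most $b$ of the second is expressible in monadic second-order logic. Such a separator can therefore be found in parameterized linear time [Cou90, Bod96]. ∎

*Proof of Main Lemma 4.* Apply Lemma 8.1 for all $O(k^4)$ choices of $i,j,a,b$. For each cut found, list the deletion of one of its elements.

Let $\Phi$ be a feasible edit of minimum size that touches $q_s$, and let $G_\Phi$ be the edited graph. The edit touches at most $2k$ vertices. By (C1), there are $i\le6k+1$ and $j\ge h-6k$ such that it touches no vertex of $(N(q_i)\cup N(q_j))\setminus A$. Fix these indices. Then $q_s\in B$, and $Q\cup Q'$ is untouched.

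No edge inside $A$ is deleted, since its ends would form a hole with two non-adjacent untouched vertices of the clean path. So the only operations inside $N(B)$ are deletions of vertices of $A$. Let $A'$ be the surviving part of $A$.

Let $\Phi_0\subsetneq\Phi$ consist of the operations that do not touch $B$, and let $G_0$ be the result of applying them to $G$. Then $G_0-B=G_\Phi-B$ is chordal. The closed neighborhood of $B$ in $G_0$ is $W=A'\cup Q\cup B\cup Q'$, and $G_0[W]=G[W]$ is chordal.

By the minimality of $\Phi$, the graph $G_0$ has a hole. This hole meets $B$ and leaves $W$. By Lemma 3.2, $G_0$ has a $Q$–$Q'$ path $O$ with interior outside $W$. This path is also present in $G_\Phi$.

*Claim.* The vertices and edges of $G[B]$ deleted by $\Phi$ form a cut.

Suppose not. Perform the deletions of $\Phi$ in $G[Q\cup B\cup Q']$, and take a shortest $Q$–$Q'$ path in the result. It has at least $14k$ interior vertices, so some three consecutive interior vertices $y_1,y_2,y_3$ are untouched. In $G_\Phi$, the vertices $y_1$ and $y_3$ are non-adjacent. They are the only neighbors of $y_2$ on this path, in $Q\cup Q'$, or on $O$. Closing the path through the cliques $Q,Q'$ and through $O$, we obtain a hole in $G_\Phi$ by Lemma 3.1(a). This contradiction proves the claim.

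Let $\Psi$ be the minimal cut computed for $(i,j)$ and for the numbers of vertices and edges in the cut of the claim. Let $G_1$ be obtained by deleting $\Psi$ from $G_0$. The operations that produce $G_1$ from $G$ respect all three budgets and include a listed operation. It remains to show that $G_1$ is chordal.

Delete $\Psi$ from $G[Q\cup B\cup Q']$. Let $V_1$ be the component containing $Q$, and let $V_2$ consist of the other surviving vertices. By minimality, each edge of $\Psi$ joins $V_1$ to $V_2$. So the part of $G_1$ on the surviving vertices of $W$ consists of the chordal graphs $G[A'\cup V_1]$ and $G[A'\cup V_2]$, glued along the clique $A'$. It is therefore chordal.

Also $G_1-B=G_0-B$ is chordal. A hole of $G_1$ would thus meet $B$ and leave $W$. By Lemma 3.2, a maximal arc of it in $B$ would have one outer neighbor in $Q$ and one in $Q'$. This contradicts that $\Psi$ is a cut. ∎
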